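\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\les}{\lesssim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\esup}{ess\,sup}

\title{On asymptotic stability of domain walls\\
for the relativistic Ginzburg--Landau equation\\ in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the flat domain wall, and every finite energy wave travelling
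along it, is asymptotically stable for relativistic scalar field equations in
two space dimensions. The kink is assumed to have neither an internal mode nor a
threshold resonance, as in the $\phi^6$ model. The perturbations are
small in the energy space, and no symmetry, weights or additional smoothness are
required. Near the wall, and uniformly along it, the solution converges to a kink
displaced by a solution of the free one-dimensional wave equation. The proof
rests on a modulation in null coordinates and on a local conservation law for the
symplectic current.
\end{abstract}

\section{Introduction}

A field with several ground states can form interfaces between them, known as
domain walls. In the plane a wall behaves as a relativistic string: it carries
vibrations, and it radiates when the vibrations collide. We study the long time
outcome of this process for the equation
\begin{equation}\label{e}
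\phi_{tt}=\phi_{xx}+\phi_{yy}-U'(\phi),\qquad (x,y)\in\R^2 ,
\end{equation}
where $\phi$ is real valued. Our first assumption describes the potential.
\medskip

\noindent{\bf Condition U1.} {\it The potential $U\ge0$ is smooth,
$|U'''(s)|\le C(1+|s|)^p$ for some $p\ge2$, and for some $a_-<a_+$ and $m_\pm>0$}
\[
U(a_\pm)=0,\qquad U''(a_\pm)=m_\pm^2,\qquad U>0\ \text{ on }(a_-,a_+).
\]
Set $m=\min(m_-,m_+)$. The kink $K$ is a solution of $K'=\sqrt{2U(K)}$ with
$K(\pm\infty)=a_\pm$. All its derivatives are $O(e^{-m|x|})$. The static solution
$\phi=K(x)$ is the flat wall. It belongs to an infinite dimensional family of
exact solutions, found in \cite{VV}:
\begin{equation}\label{tw}
\phi=K(x-f(t\mp y)),\qquad f\ \text{arbitrary}.
\end{equation}
These travelling waves keep their shape forever, so the flat wall cannot attract
nearby solutions uniformly in $y$. Waves of opposite directions do not
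superpose: $K(x-f_+(t-y)-f_-(t+y))$ is in general not a solution. We will show
that it is nevertheless the general form of the long time asymptotics.

The second assumption concerns the operator
\[
L=-\pa_x^2+U''(K(x)).
\]
Its essential spectrum is $[m^2,\infty)$. Since $LK'=0$ and $K'>0$, the bottom
of its spectrum is the simple eigenvalue $0$.
\medskip

\noindent{\bf Condition U2.} {\it For $0<\lambda\le m^2$ the equation
$L\psi=\lambda\psi$ has no bounded solution $\psi\ne0$.}
\medskip

Thus there is no internal mode and no resonance at $m^2$. This is the spectral
assumption of Kopylova and Komech \cite{KK} for the problem on the line. Their
flatness condition at $a_\pm$ is not needed here, and $m_-\ne m_+$ is allowed.
Both conditions hold for the $\phi^6$ model $U=\frac12\phi^2(1-\phi^2)^2$. This
and other examples are checked in Appendix \ref{ex}.

Our main result is the asymptotics
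\begin{equation}\label{as}
\sup_{y\in\R}\int_{-R}^{R}
\big|\phi\big(t,x+f_+(t-y)+f_-(t+y),y\big)-K(x)\big|^2dx\to0,\qquad t\to+\infty,
\end{equation}
for every $R>0$, with some profiles $f_\pm$ such that $f_\pm'\in L^2(\R)$. It holds
for all initial states close in $H^1\oplus L^2$ to the flat wall, or to any wave
\eqref{tw} with $f'\in L^2(\R)$, however large.
\medskip

The earlier work closest to this result is the following.
\medskip

\noindent$\bullet$ {\it Kinks on the line.} Orbital stability goes back to
\cite{HPW}. Asymptotic stability of moving kinks was proved in \cite{KK}, for
weighted perturbations and potentials which are quadratic to high order at $a_\pm$.
Local asymptotic stability in the energy space was obtained in \cite{KMM1} for odd
perturbations of the $\phi^4$ kink, in \cite{KMMV} under a repulsivity condition
which covers $\phi^6$, and in \cite{CLY} in the presence of an internal mode. For
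the sine-Gordon kink see \cite{CL}. In these problems the modulation parameters,
when present, obey ordinary differential equations.
\medskip

\noindent$\bullet$ {\it Walls in three dimensions.} Cuccagna \cite{Cu} proved the
asymptotic stability of the flat $\phi^4$ wall in $\R^3$ for compactly supported
perturbations small in $H^{24}\oplus H^{23}$. There the displacement of the wall
solves a wave equation in two space variables, and it decays. The case of $\R^2$
is listed as open in \cite{Cu}.
\medskip

\noindent$\bullet$ {\it Thin walls and strings.} In the thin wall limit, and on
bounded macroscopic time intervals, walls follow timelike minimal surfaces
\cite{J}. Small solutions of the minimal surface equation are global \cite{Li}, as
are those of one-dimensional semilinear wave equations with a null condition
\cite{LYY}. Collisions of the waves \eqref{tw} in the field theory were studied
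numerically in \cite{BJQU}.
\medskip

We know of no previous asymptotic stability theorem for walls of \eqref{e}, for
any potential. Our theorem settles the two-dimensional problem under {\bf U1} and
{\bf U2}. It does not cover the $\phi^4$ and sine-Gordon potentials, which violate
{\bf U2}, so the question of \cite{Cu} remains open for the quartic potential
itself. The convergence is local in the direction across the wall, and we do not
describe the radiation far from it.

We take from \cite{KK} the plan of the proof. The translation mode is separated
by the symplectic form, so that the modulation is driven by quadratic terms. The
remainder is estimated in a weighted norm by means of a frozen linear operator,
and the two estimates are closed by majorants. For the remainder we use the virial
identity and the treatment of cubic terms of Kowalczyk, Martel and Mu\~noz
\cite{KMM2}, and we combine them with a Kato smoothing estimate as Cuccagna and
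Maeda do \cite{CM}. Estimating products of opposite waves by energy fluxes is a
standard device for one-dimensional null forms, cf.\ \cite{LYY}.

The new difficulty is that the modulation parameter is a field which does not
decay and has only one derivative in $L^2$. Three constructions deal with it.
\medskip

\noindent I. We follow the wall by a smoother function $\si(t,y)$, defined by a
damped wave equation. Its null derivatives record the two short waves on the wall.
\medskip

\noindent II. We build from $\si$ a profile which reproduces every solution
\eqref{tw} exactly. Its error is controlled by products of opposite waves and by
a small multiple of the remainder.
\medskip

\noindent III. The symplectic orthogonality condition of \cite{KK} is replaced by
a local conservation law. Its source is integrable over the whole $(t,y)$ plane.
\medskip

Section \ref{main} states the theorem. Sections \ref{proj} and \ref{dec} decompose
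the solution, Section \ref{lin} treats the linearized equation, and Section
\ref{mod} derives the modulation equation. The majorants are bounded in Section
\ref{maj}, and \eqref{as} is obtained in Section \ref{asy}. The appendices contain
the virial estimate and the examples.

\section{Main results}\label{main}

\subsection{Existence of dynamics}
We write $\|\cdot\|$ and $\ip{\cdot}{\cdot}$ for the norm and the scalar product of
$L^2(\R_x)$. Thus $\|\phi_t\|$, for example, is a function of $(t,y)$. Put
$K_q=K(\cdot-q)$, $M=\|K'\|^2$ and $\langle x\rangle=(1+x^2)^{1/2}$. Constants in
$\les$ and $O(\cdot)$ depend only on $U$. For $\psi\in K+H^1(\R)$ let
\begin{equation}\label{B}
B(\psi)=\int\Big[\frac12\psi'^2+U(\psi)\Big]dx-M
=\frac12\big\|\psi'-\sqrt{2U(\psi)}\big\|^2\ge0 .
\end{equation}
Since $K''=U'(K)$ and $U\ge0$,
\begin{equation}\label{B2}
B(K_q+w)=\int\Big[\frac12w'^2+U(K_q+w)-U(K_q)-U'(K_q)w\Big]dx
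\ge\frac12\|w'\|^2-C\|w\|^2 .
\end{equation}

\begin{definition}
The phase space $\mathcal E$ consists of the pairs $(\phi_0,\pi_0)$ such that
$\phi_0-K\in H^1(\R\times I)$ for each bounded interval $I$, $\pi_0\in L^2(\R^2)$, and
\[
E_\pm:=\int\Big[\frac12\|\pi_0\mp\pa_y\phi_0\|^2+B(\phi_0(\cdot,y))\Big]dy<\infty .
\]
\end{definition}
Here $E_\pm=E\pm P$, where $E$ is the energy in excess of the flat wall and $P$ is
the momentum along it. We use the null coordinates
\[
u=\frac{t-y}2,\quad v=\frac{t+y}2,\qquad \pa_u=\pa_t-\pa_y,\quad\pa_v=\pa_t+\pa_y,
\]
in which \eqref{e} reads $\phi_{uv}=\phi_{xx}-U'(\phi)$. We abbreviate
$B=B(\phi(t,\cdot,y))$.

\begin{pro}\label{dyn}
Let {\bf U1} hold and $(\phi_0,\pi_0)\in\mathcal E$.

\noindent i) There is a unique global solution with these data such that
$(\phi-K,\phi_t)$ is continuous in $t$ with values in $H^1\oplus L^2$ on each strip
$\R\times I$.

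\noindent ii) For every spacelike line $\ell$ in the $(t,y)$ plane, and almost
every null line,
\begin{equation}\label{flux}
\int_\ell\|\phi_u\|^2|du|+2B|dv|\le E_+,\qquad
\int_\ell\|\phi_v\|^2|dv|+2B|du|\le E_- .
\end{equation}
iii) For $\lambda>0$ the function $\phi(\lambda u,v/\lambda,x)$ is a solution of the
same class. Its energies are at most $\lambda E_+$ and $E_-/\lambda$.
\end{pro}
\begin{proof}
i) By finite speed of propagation we may cut off the data in $y$ and assume
$\phi_0-K\in H^1(\R^2)$. The map $w\mapsto U'(K+w)-U'(K)$ is Lipschitz from bounded
sets of $H^1(\R^2)$ to $L^2(\R^2)$. The usual contraction argument gives a local
solution, continuous dependence, persistence of $H^2\oplus H^1$ regularity and
conservation of $E$. The energy bounds $\phi_t$ and $\phi_y$ in $L^2(\R^2)$. On
bounded time intervals it therefore bounds $\phi-K$, and then $\pa_x(\phi-K)$ by
\eqref{B2}. So the solution is global.

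ii) For regular solutions $\pa_v\|\phi_u\|^2+2\pa_uB=0$, so the form
$\|\phi_u\|^2du-2B\,dv$ is closed. Any segment of $\ell$ can be prolonged by null
segments to a broken line with both ends on $t=0$, along which $du\ge0\ge dv$. The
form is nonnegative on each piece, and Stokes' formula gives the first bound. The
second is symmetric. General data are reached by approximation. Indeed, $\phi-K$
solves the linear wave equation with a source which is in $L^2(\R_x)$, locally square
integrably in $(t,y)$. By the energy inequality, its Cauchy data on the planes
$\R_x\times\ell$ with spacelike $\ell$ belong to $H^1\oplus L^2$ locally along
$\ell$. They are continuous with respect to the initial data and to parallel
shifts of $\ell$.

iii) The equation is invariant under this substitution. It remains to use the last
remark and \eqref{flux} on the line $u/\lambda+\lambda v=0$.
\end{proof}

\subsection{Travelling waves and main result}
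Fix $\mu=\min(m/2,1)$.

\begin{theorem}\label{thm}
Let {\bf U1} and {\bf U2} hold. There are $\ve_0,C>0$ with the following property.
Let $\phi$ be a solution with data in $\mathcal E$ such that
\begin{equation}\label{small}
E_+E_-\le\ve^4,\qquad 0<\ve\le\ve_0 .
\end{equation}
Then $q\mapsto\|\phi(t,\cdot,y)-K_q\|$ has a unique minimum point $h(t,y)$, which
is continuous, and:

\noindent i) The remainder $\Psi(t,x,y)=\phi(t,x+h(t,y),y)-K(x)$ satisfies
$\|\Psi\|\le C\ve$ for all $t,y$, and
\begin{gather}
\int_{\R^3}e^{-\mu|x|}(\Psi^2+\Psi_x^2)\,dx\,dy\,dt\le C\ve^2,\label{T1}\\
\int e^{-\mu|x|}\Psi^2(t,x,y)\,dx\to0,\qquad |t|+|y|\to\infty .\label{T2}
\end{gather}
ii) There exist $f_\pm\in H^1_{\rm loc}(\R)$ with $2M\|f_\pm'\|^2_{L^2}\le E_\pm$ such that
\begin{equation}\label{T3}
h(t,y)=f_+(t-y)+f_-(t+y)+\delta(t,y),
\end{equation}
where $|\delta|\le C\ve$ everywhere, and $\delta(t,y)\to0$ as $t+|y|\to+\infty$.

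In particular, the asymptotics \eqref{as} holds.
\end{theorem}

Only the product $E_+E_-=E^2-P^2$ has to be small. It vanishes on the waves
\eqref{tw}, which leads to the next statement. The case $f=0$ is the flat wall.

\begin{cor}\label{cor}
Let {\bf U1} and {\bf U2} hold, and $f'\in L^2(\R)$. Let the initial state differ
from that of $K(x-f(t-y))$ by $X_0\in H^1(\R^2)\oplus L^2(\R^2)$ with sufficiently
small norm $d$. Then Theorem \ref{thm} applies, and
\[
\|f_+'-f'\|_{L^2}+\|f_-'\|_{L^2}\to0,\qquad d\to0 .
\]
If in addition $f'$ has compact support and $X_0$ vanishes for large $|y|$, then
$\phi(t)\to K(x-q_+)$ in $L^2_{\rm loc}(\R^2)$ as $t\to+\infty$, with a constant $q_+$.
\end{cor}

Time reversal gives the same results for $t\to-\infty$. By Proposition \ref{dyn} iii),
it suffices to prove Theorem \ref{thm} when
\begin{equation}\label{small2}
E_+\le\ve^2,\qquad E_-\le\ve^2 .
\end{equation}
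Indeed, a suitable $\lambda$ turns \eqref{small} into \eqref{small2}. The substitution
preserves $dt\,dy$ and the conditions $|t|+|y|\to\infty$ and
$t+|y|=2\max(u,v)\to+\infty$, and it multiplies $\|f_\pm'\|_{L^2}^2$ by
$\lambda^{\pm1}$. We assume \eqref{small2}, with $\ve$ small, from now on.

\section{Projection onto the manifold of kinks}\label{proj}

For scalar functions on the $(t,y)$ plane, $\|\cdot\|_q$ is the norm of
$L^q(du\,dv)$. We also set
\[
\|f\|_{F_0}=\esup_t\|f\|_{L^2_y},\qquad
\|f\|_{F_+}=\|f\|_{F_0}+\esup_v\|f\|_{L^2_u},\qquad
\|f\|_{X_+}=\big\|\esup_v|f|\big\|_{L^2_u},
\]
and define $F_-$, $X_-$ by exchanging $u$ and $v$. By Fubini's theorem,
\begin{equation}\label{bil}
\|fg\|_2\le\|f\|_{X_\pm}\|g\|_{F_\mp}.
\end{equation}
We write $f\in\ve F$ if $\|f\|_F\les\ve$. The bounds \eqref{flux} give
\begin{equation}\label{fl}
\|\phi_u\|\in\ve F_+,\qquad\|\phi_v\|\in\ve F_-,\qquad B^{1/2}\in\ve F_+\cap\ve F_- .
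\end{equation}
In particular, $\phi-K$ is H\"older continuous in $(t,y)$ with values in $L^2(\R_x)$,
with exponent $1/2$ and constant $O(\ve)$.

\begin{lemma}\label{var}
There is $\delta_0>0$ such that the following holds for
$d(\psi)=\inf_q\|\psi-K_q\|$.

\noindent i) If $\psi\in K+H^1$ and $B(\psi)\le\delta_0$, then $d(\psi)^2\les B(\psi)$.

\noindent ii) If $\psi\in K+L^2$ and $d(\psi)<\delta_0$, the infimum is attained at a
unique point $h$, which depends smoothly on $\psi$, and
\begin{equation}\label{dh}
\ip{\psi-K_h}{K_h'}=0,\qquad
\big(M-\ip{\psi-K_h}{K_h''}\big)\,dh=-\ip{d\psi}{K_h'} .
\end{equation}
\end{lemma}
\begin{proof}
i) The argument is classical, cf.\ \cite{HPW}. It suffices to consider a sequence
with $B(\psi_n)\to0$, translated so that $\psi_n(0)=K(0)$. Let $G$ be a primitive of
$\sqrt{2U}$. The total variation of $G(\psi_n)$ is at most $M+B(\psi_n)$, and its
total increment is $M$. Hence
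\begin{equation}\label{mon}
G(\psi_n(x))-G(\psi_n(x'))\le B(\psi_n)/2,\qquad-\infty\le x<x'\le\infty .
\end{equation}
On a neighborhood of $[a_-,a_+]$ the function $G$ is strictly increasing and
$\sqrt{2U}$ is Lipschitz. By \eqref{mon}, the values of $\psi_n$ eventually lie in
this neighborhood. Then \eqref{B} and Gronwall's inequality give $\psi_n\to K$
locally uniformly, and \eqref{mon} makes the convergence uniform. Choose $q_n\to0$
so that $w_n=\psi_n-K_{q_n}$ is orthogonal to $K'_{q_n}$. As $w_n\to0$ uniformly,
the identity in \eqref{B2} and the spectral gap of $L$ yield
$B(\psi_n)\gtrsim\|w_n\|^2$ for large $n$.

ii) We have $\|K_q-K_{q'}\|\gtrsim\min(1,|q-q'|)$, and this norm tends to infinity
with $|q-q'|$. So minimum points exist and lie in an interval of length
$O(\delta_0)$. There the second derivative of $\frac12\|\psi-K_q\|^2$ equals
$M-\ip{\psi-K_q}{K_q''}\ge M/2$. The implicit function theorem completes the proof.
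\end{proof}

\begin{lemma}\label{orb}
The function $h(t,y)$ is defined everywhere, and is H\"older continuous with
exponent $1/2$ and constant $O(\ve)$. The difference $w^0=\phi-K_h$ satisfies
\begin{equation}\label{w0}
\|w^0\|^2_{H^1_x}\les B,\qquad\sup_{t,y}\|w^0\|_{L^q_x}\le C_q\ve,\quad2\le q<\infty .
\end{equation}
\end{lemma}
\begin{proof}
For fixed $t$, each unit interval contains a point $y$ with $B\le\ve^2$. By Lemma
\ref{var} i) and the H\"older continuity of $\phi$, we get $d(\phi)\les\ve$ everywhere.
So $h$ is defined, and \eqref{dh} gives $|h_u|\les\|\phi_u\|$ and
$|h_v|\les\|\phi_v\|$. With \eqref{fl}, this implies the H\"older bound. Next,
$\|w^0\|^2\les B$ by Lemma \ref{var} i) if $B\le\delta_0$, and trivially otherwise.
Then \eqref{B2} gives the first bound in \eqref{w0}. Consequently
$\|w^0(t)\|_{H^1(\R^2)}\les\ve$. The second bound follows from the trace theorem and
$H^{1/2}(\R)\subset L^q(\R)$.
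\end{proof}

\section{Decomposition of the dynamics}\label{dec}

The equation for $w^0$ contains $h_uh_v$, which the energy does not control in
$L^2$. We therefore use a different decomposition.

\subsection{The smoothed position}
Let
\[
S_uf(u,v)=\int_0^\infty e^{-s}f(u-s,v)\,ds ,
\]
define $S_v$ similarly, and put $S=S_uS_v$. On tempered distributions
$S_u=(1+\pa_u)^{-1}$ and $\pa_uS_u=1-S_u$. These averaging operators do not increase
the norms of $L^\infty$, $F_0$ and $F_\pm$. Set
\[
\Gamma(q)=\Gamma(q;t,y)=q-M^{-1}\ip{\phi-K_q}{K_q'} .
\]
Then $\Gamma(h)=h$ and $\Gamma'(q)=M^{-1}\ip{\phi-K_q}{K_q''}$.

\begin{lemma}\label{sig}
There is a function $\si=h+O(\ve)$ such that $\si=Sg$ with $g=\Gamma(\si)$. The
derivatives
\[
r=\si_u,\qquad l=\si_v,\qquad c=\si_{uv}
\]
are uniformly continuous and $O(\ve)$, and $g=\si+r+l+c$. Moreover,
\begin{equation}\label{n}
n_+:=|r|+|r_u|+|c|\in\ve F_+,\qquad n_-:=|l|+|l_v|+|c|\in\ve F_- .
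\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{orb}, $|Sh-h|\le C_1\ve$. For $|q-h|\le2C_1\ve$ we have
$|\Gamma'(q)|\le C\ve\le1/2$. Hence $\si\mapsto S\Gamma(\si)$ is a contraction of the
set of continuous functions with $|\si-h|\le2C_1\ve$. For its fixed point,
\[
r=(1-S_u)S_vg,\qquad l=S_u(1-S_v)g,\qquad c=(1-S_u)(1-S_v)g .
\]
Adding these gives $g=\si+r+l+c$. The three functions are $O(\ve)$, since $g-h$,
$(1-S_u)h$ and $(1-S_v)h$ are. So $\si$ is Lipschitz, and then $g,r,l,c$ are
uniformly continuous. Further,
\begin{equation}\label{gu}
g_u=\theta r-M^{-1}\ip{\phi_u}{K_\si'},\qquad\theta=\Gamma'(\si)=O(\ve).
\end{equation}
Thus $r=Sg_u=S(\theta r)+r_0$ with $r_0\in\ve F_+$. Iterate this identity. The
remainder tends to zero uniformly and the series converges in $F_+$, so
$r\in\ve F_+$. Therefore $g_u$, $r_u=(1-S_u)S_vg_u$ and $c=S_u(1-S_v)g_u$ belong to
$\ve F_+$. The bound for $n_-$ is symmetric.
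\end{proof}

\subsection{The profile}
Let $z=x-\si(t,y)$. The symbol $\cO(a)$ denotes a function which is bounded,
together with its first two $x$-derivatives, by $Cae^{-m|z|}$.

The function $\kappa(s)=-M^{-1}\ip{K_s-K}{K'}$ satisfies $\kappa(0)=\kappa''(0)=0$ and
$\kappa'(0)=1$. Let $\alpha$ be its inverse near $0$, and put
\[
k(s,z)=K(z-\alpha(s))-K(z),\qquad \Pi(r,l,z)=K(z)+k(r,z)+k(l,z).
\]
A dot on $k$ means $\pa_s$, a prime on $k$ or $\Pi$ means $\pa_z$, and the argument
$z$ is omitted. Our decomposition is
\begin{equation}\label{split}
\phi=\Phi+w,\qquad\Phi=\Pi(r,l,x-\si).
\end{equation}
We have $\ip{k(s)}{K'}=-Ms$ and $\ip{\phi-K_\si}{K'_\si}=-M(g-\si)$. Therefore
\begin{equation}\label{ort}
\ip{w}{K_\si'}=-Mc .
\end{equation}
If $r=0$ or $l=0$, then $\Pi$ is a translate of $K$. A smooth function of $(r,l)$
which vanishes on both axes is bounded by $|rl|$ times the supremum of its mixed
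derivative. Hence, with $\tilde h=\si+\alpha(r)+\alpha(l)$,
\begin{equation}\label{rl}
\Phi-K_{\tilde h}=\cO(|rl|),\qquad\Phi_{xx}-U'(\Phi)=\cO(|rl|),\qquad
\|\Phi_x\|^2=M+O(|rl|).
\end{equation}
Since $r_v=l_u=c$,
\begin{equation}\label{Phiu}
\begin{aligned}
\Phi_u&=-r\Phi_x+\dot k(r)r_u+\dot k(l)c=\cO(n_+),\\
\Phi_v&=-l\Phi_x+\dot k(l)l_v+\dot k(r)c=\cO(n_-).
\end{aligned}
\end{equation}

Let $A\ge4/\mu$ be a large number, to be fixed in Section \ref{maj}. Until then,
constants depending on $A$ are written $C_A$. We measure $w$ near the wall by
\[
\om=\|e^{-\mu|z|/2}w\|,\qquad D=\|(\zeta w)_x\|,\qquad\text{where }\
\zeta=(\cosh z)^{-1/A},
\]
and we put $\nu=\om+|rl|$. Note that $e^{-|z|/A}\le\zeta\le2e^{-|z|/A}$ and
$|\zeta'|\le\zeta/A$. Since $|w|\les\om$ at some point with $|z|\le1$,
\begin{equation}\label{pt}
|\zeta w|\les\om+\langle z\rangle^{1/2}D .
\end{equation}

\begin{lemma}\label{apr}
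We have $\sup_{t,y}\|w\|_{L^q_x}\le C_q\ve$ for $2\le q<\infty$, and
\begin{gather}
\|w\|_{H^1_x},\ \nu\in\ve F_+\cap\ve F_-,\qquad\|w_u\|\in\ve F_+,\qquad
\|w_v\|\in\ve F_-,\label{wF}\\
|c|\les\om,\qquad|h-\tilde h|\les\nu,\qquad w^0=w+\cO(\nu).\label{hh}
\end{gather}
\end{lemma}
\begin{proof}
The numbers $h,\tilde h,\si$ differ by $O(\ve)$, and \eqref{rl} gives
\[
w-w^0=K_h-K_{\tilde h}+\cO(|rl|).
\]
This and \eqref{w0} imply the $L^q$ bounds. Pairing the identity with $K'_\si$ and using
\eqref{ort}, we find $|h-\tilde h|\les|c|+\|w^0\|+|rl|$. Hence
$\|w\|_{H^1_x}\les B^{1/2}+|c|+|rl|$, and \eqref{wF} follows from \eqref{fl}, \eqref{n}
and \eqref{Phiu}. Pairing instead with $K_h'$, which is orthogonal to $w^0$, gives
$|h-\tilde h|\les\nu$, and so $w^0=w+\cO(\nu)$. The bound for $c$ follows from
\eqref{ort}.
\end{proof}

\subsection{Equation for the transversal component}
Substitution of \eqref{split} into \eqref{e} gives
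\begin{equation}\label{weq}
w_{uv}-w_{xx}+U''(\Phi)w+N=-\cR,
\end{equation}
where
\[
N=U'(\Phi+w)-U'(\Phi)-U''(\Phi)w,\qquad\cR=\Phi_{uv}-\Phi_{xx}+U'(\Phi).
\]
By {\bf U1}, $|N|\les w^2(1+|w|)^p$. We claim that
\begin{equation}\label{N}
\int\langle z\rangle e^{-m|z|}|N|\,dx\les\om\min(\ve,\om+D).
\end{equation}
The weight is $O(e^{-3\mu|z|/2})$, so the integral is at most
$C\om\|e^{-\mu|z|}w(1+|w|)^p\|$. The last norm is $O(\ve)$ by Lemma \ref{apr}. It is
also $O(\om+D)$, because $e^{-\mu|z|/2}|w|\les\om+D$ by \eqref{pt}.

The products of opposite waves are collected in
\[
J=|r|\,(\|w_v\|+n_-)+|l|\,(\|w_u\|+n_+).
\]
In particular $|rl|\le J$.

\begin{lemma}\label{res}
We have $|g_{uv}|\les\ve\om+J$, and $\cR=\cO(\rho)$, where
\[
\rho:=J+|c|+|c_u|+|c_v|+|c|(n_++n_-)\in\ve F_0 .
\]
\end{lemma}
\begin{proof}
Differentiate \eqref{gu} in $v$ and use $\ip{K'}{K''}=0$:
\[
Mg_{uv}=M\theta c+r\ip{\phi_v}{K''_\si}+l\ip{\phi_u}{K''_\si}
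-rl\ip{\phi-K_\si}{K'''_\si}-\ip{\phi_{uv}}{K'_\si}.
\]
The first four terms are $O(\ve\om+J)$. In the last one,
\begin{equation}\label{phiuv}
\phi_{uv}=[\Phi_{xx}-U'(\Phi)]+[w_{xx}-U''(\Phi)w]-N .
\end{equation}
The first bracket contributes $O(|rl|)$ by \eqref{rl}. The second contributes
$O(\ve\om)$, since $LK'=0$ and $\Phi-K_\si=\cO(\ve)$. The term $N$ contributes
$O(\ve\om)$ by \eqref{N}. This proves the first claim, and shows that
$g_{uv}\in\ve F_0$. Now
\begin{equation}\label{cg}
c=Sg_{uv},\qquad c_u=(1-S_u)S_vg_{uv},\qquad c_v=S_u(1-S_v)g_{uv},
\end{equation}
so $\rho\in\ve F_0$. Finally, \eqref{Phiu} implies
\[
\Phi_{uv}=-c\Phi_x-r\Phi_{xv}+\dot k(r)c_u+\dot k(l)c_v
+r_u\big(\ddot k(r)c-l\dot k'(r)\big)+c\big(\ddot k(l)l_v-l\dot k'(l)\big)=\cO(\rho).
\]
Together with \eqref{rl}, this gives $\cR=\cO(\rho)$.
\end{proof}

\section{Linearization on the flat wall}\label{lin}

Condition {\bf U2} is used only in the next lemma.

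\begin{lemma}\label{stat}
Let $\lambda\in\R$. Let $\xi\in H^1(\R)$ and $F,G\in L^2(\R)$ be compactly supported
complex functions with $(L-\lambda)\xi=F+G'$. Then, uniformly in $\lambda$,
\[
\|e^{-\mu|x|/2}\xi\|\les\|F\|_{L^1}+\|G\|_{L^1}+|\ip{\xi}{K'}| .
\]
\end{lemma}
\begin{proof}
{\it Step i)} Let $|\lambda|\le\lambda_0$ with a small $\lambda_0>0$. On the
orthogonal complement of $K'$, the resolvent is uniformly bounded from $L^2$ to $H^2$,
and by duality from $H^{-2}$ to $L^2$. The claim follows, since $L^1\subset H^{-1}$.

{\it Step ii)} Let $|\lambda|\ge\lambda_0$, $\Lambda=(1+|\lambda|)^{1/2}$, and
$k_\pm=(\lambda-m_\pm^2)^{1/2}\in[0,\infty)\cup i(0,\infty)$. Consider the Jost
solutions $\psi_\pm\sim e^{\pm ik_\pm x}$, $x\to\pm\infty$, of $L\psi=\lambda\psi$
(cf.\ \cite{DT}). Put $V_\pm=U''(K)-m_\pm^2$. For $x\ge0$ and $x\le0$ respectively,
\begin{align*}
\psi_+(x)&=e^{ik_+x}+\int_x^\infty\frac{\sin k_+(s-x)}{k_+}V_+\psi_+\,ds,\\
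\psi_+(x)&=\psi_+(0)\cos k_-x+\psi_+'(0)\frac{\sin k_-x}{k_-}
+\int_x^0\frac{\sin k_-(s-x)}{k_-}V_-\psi_+\,ds .
\end{align*}
The function $V_\pm$ decays exponentially at $\pm\infty$, and
$|k_\pm^{-1}\sin k_\pm s|\les\Lambda^{-1}\langle s\rangle e^{|s|\operatorname{Im}k_\pm}$.
So the Volterra iterations converge, the Cauchy data of $\psi_+$ are continuous in
$\lambda$, and
\begin{gather*}
\psi_+(0)=1+O(\Lambda^{-1}),\qquad\psi_+'(0)=ik_++O(1),\\
|\psi_+|+\Lambda^{-1}|\psi_+'|\les
\begin{cases}e^{-x\operatorname{Im}k_+},&x\ge0,\\
\langle x\rangle e^{|x|\operatorname{Im}k_-},&x\le0.\end{cases}
\end{gather*}
The mirror statements hold for $\psi_-$.

{\it Step iii)} The Wronskian
$W=\psi_-'\psi_+-\psi_-\psi_+'=-i(k_++k_-)+O(1)$ does not vanish. Otherwise
$\psi_+=\beta\psi_-$ with $\beta\ne0$, and this solution is bounded. For $\lambda<0$
it would be an eigenfunction of $L\ge0$. For $0<\lambda\le m^2$ it is excluded by
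{\bf U2}. For $\lambda>m^2$, the constant $\operatorname{Im}(\overline{\psi_+}\psi_+')$
would equal both $\operatorname{Re}k_+$ and $-|\beta|^2\operatorname{Re}k_-$. This is
impossible, since $\operatorname{Re}k_\pm\ge0$ and one of them is positive. By
continuity, $|W|\gtrsim\Lambda$.

Hence the Green function $\mathcal G(x,s)=\psi_-(\min(x,s))\psi_+(\max(x,s))/W$
satisfies
\[
|\mathcal G|+|\pa_s\mathcal G|\les\min(\langle x\rangle,\langle s\rangle).
\]
As $\xi$ has compact support, $\xi(x)=\int(\mathcal GF-\pa_s\mathcal G\,G)\,ds$. The
claim follows.
\end{proof}

\begin{cor}\label{kato}
Let $\xi,\xi_z,F,G\in L^2(\R^3)$ be functions of $(t,y,z)$ supported in $|z|\le2A$,
and let $\xi_{uv}+L\xi=F+G_z$, with $L$ acting in $z$. Then
\[
\|e^{-\mu|z|/2}\xi\|_{L^2(\R^3)}\les
A^{1/2}\big(\|F\|_{L^2(\R^3)}+\|G\|_{L^2(\R^3)}\big)+\|\ip{\xi}{K'}\|_2 .
\]
\end{cor}
\begin{proof}
Take the Fourier transform in $(t,y)$, with dual variables $(\tau_1,\tau_2)$. Apply
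Lemma \ref{stat} with $\lambda=\tau_1^2-\tau_2^2$, bound the $L^1_z$ norms by $2A^{1/2}$
times the $L^2_z$ norms, and use Plancherel's theorem.
\end{proof}

\section{Modulation equation}\label{mod}

Lemma \ref{res} will place $c=r_v$ in $L^2$. To bound $r$ in $X_+$ we must integrate
in $v$, which requires more. We use the current
\begin{equation}\label{j}
j^a=\ip{\Phi_a}{\Phi_x}+\ip{w_a}{\Phi_x}-\ip{w}{\Phi_{xa}},\qquad a=u,v .
\end{equation}
Its last two terms are the local version of the symplectic product of the
perturbation with the translation vector, which is set to zero in \cite{KK}.

\begin{lemma}\label{modl}
There is a function $b=\tilde h+O(\nu)$, with $b_u,b_v\in\ve F_0$, such that
\begin{equation}\label{beq}
b_{uv}=\pa_ve_++\pa_ue_-+Q,\qquad|Q|\les(\om+D+\rho)^2,
\end{equation}
where
\begin{equation}\label{epm}
e_+=-M^{-1}\ip{w}{\Phi_{xu}}+O(|rl|n_+),\qquad
e_-=-M^{-1}\ip{w}{\Phi_{xv}}+O(|rl|n_-).
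\end{equation}
In particular $|e_\pm|\les\nu n_\pm$.
\end{lemma}
\begin{proof}
{\it Step i)} By Lemma \ref{res}, $w_{uv}$ is locally square integrable with values
in $H^{-1}_x$, and $\Phi_{uv}$ with values in $H^2_x$. So the product rule applies
to \eqref{j}. The terms $\ip{w_u}{\Phi_{xv}}$ and $\ip{w_v}{\Phi_{xu}}$ cancel, and
$\ip{\Phi_u}{\Phi_{xv}}+\ip{\Phi_v}{\Phi_{xu}}=0$. Thus
\[
\pa_vj^u+\pa_uj^v=2\ip{\phi_{uv}}{\Phi_x}-2\ip{w}{\Phi_{xuv}} .
\]
Insert \eqref{phiuv}. Its first bracket is orthogonal to $\Phi_x$, because
$U(a_-)=U(a_+)$. Its second bracket gives $\ip{w}{\pa_x(\Phi_{xx}-U'(\Phi))}$. Hence
\begin{equation}\label{div}
\pa_vj^u+\pa_uj^v=-2MQ,\qquad MQ:=\ip{N}{\Phi_x}+\ip{w}{\cR_x}.
\end{equation}
The bound for $Q$ follows from \eqref{N} and Lemma \ref{res}.

{\it Step ii)} Let $\beta(r,l)=\ip{\dot k(r)}{\Pi'(r,l)}$. Then
$\beta(r,0)=-M\alpha'(r)$ and $\beta(0,l)=-M\kappa'(\alpha(l))$. Therefore
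\[
\beta(r,l)=-M\alpha'(r)+\gamma(l)+O(|rl|),\qquad\gamma(l):=M\big(1-\kappa'(\alpha(l))\big),
\]
and $\gamma(0)=\gamma'(0)=0$. By \eqref{Phiu} and \eqref{rl},
\begin{align*}
\ip{\Phi_u}{\Phi_x}&=-r\|\Phi_x\|^2+\beta(r,l)r_u+\beta(l,r)l_u\\
&=-M\tilde h_u+\gamma(l)r_u+\gamma(r)l_u+O(|rl|n_+)\\
&=\pa_u\big[-M\tilde h+r\gamma(l)+l\gamma(r)\big]+O(|rl|n_+).
\end{align*}
The bracket is symmetric in $r$ and $l$, so the same bracket appears for
$\ip{\Phi_v}{\Phi_x}$. Define
\[
b=\tilde h-M^{-1}\big(r\gamma(l)+l\gamma(r)+\ip{w}{\Phi_x}\big).
\]
Then $j^u=-M(b_u-2e_+)$ and $j^v=-M(b_v-2e_-)$, with $e_\pm$ as in \eqref{epm}. Now
\eqref{div} is \eqref{beq}. Finally, $j^u,j^v,e_\pm\in\ve F_0$ by \eqref{n} and Lemma
\ref{apr}, which gives the bounds for $b_u,b_v$.
\end{proof}

\section{Decay for the transversal dynamics}\label{maj}

Theorem \ref{thm} will be deduced from the following bound.

\begin{pro}\label{pdec}
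For a suitable $A=A(U)$ and all sufficiently small $\ve$,
\[
\|r\|_{X_+}+\|l\|_{X_-}+\|c\|_{X_+}+\|c\|_{X_-}+\|\om+D+\rho\|_2\les\ve .
\]
\end{pro}

\subsection{Majorants}
For $T\ge0$ let
\[
\eta(t)=\big(1+e^{(t-T)/4}\big)^{-1}\big(1+e^{-(t+T)/4}\big)^{-1}.
\]
This weight increases to $1$ as $T\to\infty$. It satisfies $|\eta'|\le\eta/4$,
$|\pa_T\eta|\le\eta/2$, and
\begin{equation}\label{eta}
|\eta'|+|\eta''|+\eta(1-\eta)\les e^{-|t-T|/4}+e^{-|t+T|/4}.
\end{equation}
Since $t=u+v$,
\begin{equation}\label{Seta}
\eta|S_uf|(u,v)\le\int_0^\infty e^{-3s/4}(\eta|f|)(u-s,v)\,ds,
\end{equation}
and similarly for $S_v$. So Young's inequality applies to $S_u,S_v$ in the weighted
norms, uniformly in $T$. In particular,
\begin{equation}\label{SX}
\|\eta S_vf\|_{X_+}+\|\eta S_uf\|_{X_-}\les\|\eta f\|_2 .
\end{equation}
The majorants are
\[
\mm_1(T)=\|\eta r\|_{X_+}+\|\eta l\|_{X_-},\qquad\mm_2(T)=\|\eta\om\|_2+\|\eta D\|_2 .
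\]
We have $r=S_v(r+c)$ and $l=S_u(l+c)$, and $r,l,c,\om,D\in\ve F_0$. Hence
$\mm_j(T)\les\ve(1+T)^{1/2}$. The majorants are continuous in $T$, by the bound for
$\pa_T\eta$.

By \eqref{bil}, \eqref{n} and \eqref{wF}, $\|\eta J\|_2\les\ve\mm_1$. So
$\|\eta g_{uv}\|_2\les\ve(\mm_1+\mm_2)$ by Lemma \ref{res}. Using \eqref{cg} and
\eqref{SX}, and then \eqref{bil} for $|c|n_\pm$, we obtain
\begin{equation}\label{rho}
\|\eta c\|_{X_+}+\|\eta c\|_{X_-}+\|\eta\rho\|_2\les\ve(\mm_1+\mm_2),\qquad
\|\eta\nu\|_2\les\mm_2+\ve\mm_1 .
\end{equation}
In Appendix \ref{vir} we prove that, for $\ve$ small depending on $A$,
\begin{equation}\label{virial}
\|\eta D\|_2\les\|\eta\om\|_2+\|\eta\rho\|_2+A^{1/2}\ve .
\end{equation}

\subsection{Frozen form of the transversal dynamics}
\begin{lemma}\label{m2}
One can fix $A$ so that $\mm_2\les\ve(1+\mm_1)$ for all $T$ and all small $\ve$.
\end{lemma}
\begin{proof}
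Let a tilde on a function of $x$ denote the passage to the variable $z$, so that
$\tilde w(u,v,z)=w(u,v,z+\si)$. The chain rule gives
\[
\tilde w_{uv}=\widetilde{w_{uv}}+\pa_z\tilde G_0,\qquad G_0=rw_v+lw_u+cw+rl\,w_x .
\]
This holds in distributions, as one sees by mollifying $w$. Let $\vartheta(z)$ be a
smooth cutoff, equal to $1$ for $|z|\le A$ and to $0$ for $|z|\ge2A$, with
$|\vartheta^{(j)}|\les A^{-j}$ for $j\le2$. By \eqref{weq}, the function
$\xi=\eta\vartheta\tilde w$ solves $\xi_{uv}+L\xi=F+G_z$, where
$G=\eta\vartheta\tilde G_0$ and
\begin{align*}
F={}&-\eta(2\vartheta'\tilde w_z+\vartheta''\tilde w)
+\vartheta(2\eta'\tilde w_t+\eta''\tilde w)-\eta\vartheta'\tilde G_0\\
&-\eta\vartheta\big[\tilde\cR+\tilde N+(U''(\tilde\Phi)-U''(K))\tilde w\big].
\end{align*}
On the interval $|z|\le2A$ we have $\zeta\ge e^{-2}$. By \eqref{pt}, the norms on this
interval satisfy
\[
A^{-1/2}\|w\|_{L^\infty}+A^{-1}\|w\|_{L^2}+\|w_x\|_{L^2}\les\om+D .
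\]
So the first term of $F$ is $O(A^{-1}\mm_2)$ in $L^2(\R^3)$. The second is $O(\ve)$ by
\eqref{eta} and \eqref{wF}. On the same interval,
\[
\|N\|_{L^2}\les\|w\|_{L^\infty}\|w(1+|w|)^p\|\le C_A\ve(\om+D),\qquad
\|G_0\|_{L^2}\le J+C_A\ve(\om+D).
\]
Also $U''(\tilde\Phi)-U''(K)=O(\ve)$. With \eqref{rho} we arrive at
\[
\|F\|_{L^2(\R^3)}+\|G\|_{L^2(\R^3)}\le CA^{-1}\mm_2+C_A\ve(1+\mm_1+\mm_2).
\]
By \eqref{pt} and $A\ge4/\mu$, the part removed by the cutoff satisfies
\[
\|e^{-\mu|z|/2}(1-\vartheta)\tilde w\|\les A^{-1/2}(\om+D).
\]
Then \eqref{ort} gives $|\ip{\xi}{K'}|\les\eta|c|+A^{-1/2}\eta(\om+D)$. Corollary
\ref{kato} now bounds $\|\eta\om\|_2$, and \eqref{virial} bounds $\|\eta D\|_2$. The result is
\[
\mm_2\le CA^{-1/2}\mm_2+C_A\ve(1+\mm_1+\mm_2),
\]
with $C$ independent of $A$. Fix $A$ with $CA^{-1/2}\le1/4$, and then require
$C_A\ve\le1/4$.
\end{proof}

\subsection{Bounds for the waves on the wall}
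\begin{lemma}\label{m1}
For all $T$ we have $\mm_1\les\ve+(\mm_2+\ve\mm_1)+(\mm_2+\ve\mm_1)^2$.
\end{lemma}
\begin{proof}
By symmetry it suffices to estimate $\|\eta r\|_{X_+}$.

{\it Step i)} Let $Y=S_u(b_u-e_+)\in\ve F_0$. By \eqref{beq},
\[
(\eta Y)_v=\eta'Y+\eta(1-S_u)e_-+\eta S_uQ .
\]
Since $\eta Y\in L^2$, we have $\sup_v|\eta Y|\le\int|(\eta Y)_v|\,dv$ for almost every
$u$. So we estimate the three terms in $L^2_uL^1_v$, the inner norm being taken in $v$.

The first term is $O(\ve)$, by \eqref{eta} and Minkowski's inequality in the
coordinates $(u,t)$. By \eqref{Seta} and the Cauchy--Schwarz inequality in $v$, the
second is at most
\[
C\|\eta\nu n_-\|_{L^2_uL^1_v}\le C\|\eta\nu\|_2\|n_-\|_{F_-}\les\ve\|\eta\nu\|_2 .
\]
The kernel in \eqref{Seta} is square integrable, so the third term is at most
$C\|\eta Q\|_1$. Write $\eta=\eta^2+\eta(1-\eta)$, and use \eqref{eta} and
$\om+D+\rho\in\ve F_0$ for the second summand. This gives
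$\|\eta Q\|_1\les(\mm_2+\|\eta\rho\|_2)^2+\ve^2$. By \eqref{rho},
\begin{equation}\label{Y}
\|\eta Y\|_{X_+}\les\ve+(\mm_2+\ve\mm_1)^2 .
\end{equation}

{\it Step ii)} We recover $r$ from $Y$. Write
$b=(\si+r)+(\alpha(r)-r)+\alpha(l)+(b-\tilde h)$. Since $S_u\pa_u(\si+r)=r$, we get
$Y=r+Y_1+Y_2$, where
\[
Y_1=(1-S_u)(\alpha(r)-r),\qquad Y_2=S_u(\alpha'(l)c)+(1-S_u)(b-\tilde h)-S_ue_+ .
\]
As $|\alpha(r)-r|\les\ve|r|$, we have $\|\eta Y_1\|_{X_+}\les\ve\mm_1$. Further,
$\|\eta Y_2\|_2\les\|\eta\nu\|_2$. For the first two terms of $Y_2$ this follows from
$|c|+|b-\tilde h|\les\nu$. For the last one, at almost every $v$,
\[
\|\eta S_ue_+\|_{L^2_u}\les\|\eta e_+\|_{L^1_u}\les\|\eta\nu\|_{L^2_u}\|n_+\|_{F_+}.
\]
Finally, $r=S_v(r+c)=S_v(Y-Y_1)+S_v(c-Y_2)$. Apply \eqref{Seta} to the first summand
and \eqref{SX} to the second:
\[
\|\eta r\|_{X_+}\les\|\eta Y\|_{X_+}+\ve\mm_1+\|\eta\nu\|_2 .
\]
It remains to use \eqref{Y} and \eqref{rho}.
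\end{proof}

\begin{proof}[Proof of Proposition \ref{pdec}]
Lemmas \ref{m2} and \ref{m1} give $\mm_1\le C_*\ve(1+\mm_1)^2$, with $C_*$ independent
of $T$. If $4C_*\ve<1$, then $\mm_1$ never takes the value $1$. It is continuous and
$\mm_1(0)\les\ve$, so $\mm_1<1$ for all $T$. Hence $\mm_1+\mm_2\les\ve$. Use \eqref{rho}
and let $T\to\infty$.
\end{proof}

\section{Wall asymptotics}\label{asy}

\begin{proof}[Proof of Theorem \ref{thm}]
{\it Step i)} By Proposition \ref{pdec}, $\|\nu\|_2\les\ve$ and $\|Q\|_1\les\ve^2$. The
function $\nu$ is uniformly continuous, by Lemma \ref{sig} and the H\"older continuity
of $\phi$. Therefore
\begin{equation}\label{nu0}
\nu\to0,\qquad|u|+|v|\to\infty .
\end{equation}
We have $w^0=w+\cO(\nu)$ and $|h-\si|\les\ve$. Also $\|e^{-\mu|z|/2}w_x\|\les\om+D$,
because $w_x=\zeta^{-1}(\zeta w)_x-(\zeta'/\zeta)w$. This proves \eqref{T1} and
\eqref{T2}. The bound for $\|\Psi\|$ is contained in \eqref{w0}.

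{\it Step ii)} Put
\[
I_0=\int_u^\infty\!\!\int_v^\infty Q,\qquad I_+=\int_u^\infty e_+(u',v)\,du',\qquad
I_-=\int_v^\infty e_-(u,v')\,dv' .
\]
These functions are $O(\ve^2)$ almost everywhere, since $|e_\pm|\les\nu n_\pm$ and
$\nu,n_\pm\in\ve F_\pm$. By \eqref{beq}, $\pa_u\pa_v(b-I_0+I_++I_-)=0$. So
$b-I_0+I_++I_-=f_+(2u)+f_-(2v)$ almost everywhere, with locally bounded $f_\pm$. As
$h-b=O(\nu)$, we obtain \eqref{T3} almost everywhere, with
\[
\delta=O(\nu)+I_0-I_+-I_-=O(\ve).
\]

{\it Step iii)} We show that $\delta\to0$ as $\max(u,v)\to+\infty$, outside a null
set. This is clear for $\nu$ and $I_0$. By symmetry it remains to treat $I_-$. Let
$\Theta=k'(l,x-\si)=\cO(|l|)$. Then \eqref{Phiu} gives $\Phi_{xv}=\Theta_v+\cO(|l|+|c|)$,
and so by \eqref{epm}
\[
e_-=-M^{-1}\pa_v\ip{w}{\Theta}+O\big((|l|+|c|)(\|w\|+\|w_v\|+n_-)\big).
\]
By Proposition \ref{pdec}, $a(v)=\sup_u(|l|+|c|)$ belongs to $L^2(\R)$. Hence the
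integral of $e_-(u,\cdot)$ over any interval in $\{|v|\ge V\}$ is bounded in modulus by
\[
o_V:=C\sup_{u\in\R,\ |v|\ge V}\nu+C\|a\|_{L^2(|v|\ge V)},
\]
and $o_V\to0$ as $V\to\infty$ by \eqref{nu0}. If $v\ge V$, this gives $|I_-|\le o_V$. For
arbitrary $v$ we use $|e_-|\les\nu n_-$ on $[-V,V]$ and get
\[
|I_-(u,v)|\le2o_V+CV^{1/2}\sup_{|v'|\le V}\nu(u,v').
\]
The last term tends to zero as $u\to\infty$. Since $V$ is arbitrary, the claim follows.

{\it Step iv)} By \eqref{dh} and \eqref{hh}, $M^{1/2}|h_u|\le(1+C\nu)\|\phi_u\|$. So
\eqref{flux} and \eqref{nu0} give $M\int h_u^2\,du\le(1+o(1))E_+$ as $v\to+\infty$,
outside a null set. By Step iii), $h_u(\cdot,v)\to\pa_u[f_+(2u)]$ in distributions. Hence
$f_+'\in L^2$ and $2M\|f_+'\|_{L^2}^2\le E_+$. The same argument applies to $f_-$. Choose
the continuous representatives of $f_\pm$. Then $\delta$ is continuous, and its bounds hold
everywhere. Finally, \eqref{as} follows from \eqref{T2} and \eqref{T3}.
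\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For the travelling wave, $\phi_v=0$, $B=0$ and $\|\phi_u\|^2=4Mf'^2$. By the identity
in \eqref{B2} and the Sobolev embedding, the perturbed data satisfy $E_-\les d^2$, and
$E_+\to2M\|f'\|_{L^2}^2$ as $d\to0$. So \eqref{small} holds with $\ve=C(f)d^{1/2}$, and
$\|f_-'\|_{L^2}\les d$. By the trace theorem, $h(0,y)=f(-y)+O(d)$. Now \eqref{T3} at $t=0$
shows that $f_+'\to f'$ in distributions. The convergence is strong in $L^2$, since
$\limsup\|f_+'\|_{L^2}\le\|f'\|_{L^2}$.

Under the support assumptions, finite speed of propagation shows that $h$ is constant on
each of the rays $y=\pm(t+R)$, $t\ge0$, for large $R$. Applying \eqref{T3} along these rays,
we see that $f_\pm$ have finite limits at $+\infty$. The last claim follows from \eqref{as},
with $q_+=f_+(+\infty)+f_-(+\infty)$.
\end{proof}

\appendix
\section{Virial estimate}\label{vir}

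We prove \eqref{virial}. The first step adapts an inequality of \cite{KMM2}, where
$w$ is small in $L^\infty$. In two dimensions the energy does not provide such a bound.

\begin{lemma}\label{cub}
Almost everywhere in $(t,y)$,
$\displaystyle\int\zeta^2|w|^3(1+|w|)^p\,dx\le C_A\ve D^2$.
\end{lemma}
\begin{proof}
The function $\Xi=e^{|z|/A}|\zeta w|^3$ is comparable to $\zeta^2|w|^3$ and vanishes at
infinity. For $\pm z>0$,
\[
\big|\Xi_z\mp A^{-1}\Xi\big|\les\zeta w^2|(\zeta w)_x| .
\]
Put $I=\int\zeta^2w^4dx$. Integration from $z$ to $\pm\infty$ gives
$\sup\Xi+A^{-1}\int\Xi\les I^{1/2}D$. On the other hand,
\[
I\les\int\Xi|w|\le\Big(\sup\Xi\int\Xi\Big)^{1/2}\|w\|\les A^{1/2}\ve I^{1/2}D .
\]
Hence $I^{1/2}\les A^{1/2}\ve D$, and $\sup\Xi+\int\Xi\le C_A\ve D^2$. The integral in the
lemma is at most $C\int\Xi+C\sup\Xi\,\|w\|_{L^p}^p$, and Lemma \ref{apr} completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{virial}]
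Let $\chi(z)=\int_0^z\zeta^2$ and $Z=\chi\pa_x+\frac12\chi'$. The operator $Z$ is
skew-symmetric. Its derivative with respect to $\si$ maps $w$ to
$-\chi'w_x-\frac12\chi''w=-\zeta(\zeta w)_x$. Therefore, by \eqref{weq},
\begin{equation}\label{vid}
\pa_u\ip{w_v}{Zw}+\pa_v\ip{w_u}{Zw}
=2\ip{w_{xx}-N_1-\cR}{Zw}-\ip{rw_v+lw_u}{\zeta(\zeta w)_x},
\end{equation}
where $N_1=U'(\Phi+w)-U'(\Phi)$. Integration by parts gives
\begin{equation}\label{wxx}
\ip{w_{xx}}{Zw}=-D^2-\frac12\int(\log\zeta)''\zeta^2w^2dx\le-D^2+C\om^2,
\end{equation}
since $(\log\zeta)''=-A^{-1}\cosh^{-2}z$. These computations are first made for
mollifications of $w$. Once the identity in \eqref{wxx} is inserted, only first
derivatives of $w$ and the source $N_1+\cR\in L^2_{\rm loc}(\R^2;L^2_x)$ occur. So one can
pass to the limit in distributions.

Let $N_2=U(\Phi+w)-U(\Phi)-U'(\Phi)w$. Then $\pa_xN_2=N_1w_x+N\Phi_x$, and hence
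\[
\ip{N_1}{Zw}=\int\zeta^2\Big(\frac12N_1w-N_2\Big)dx-\int\chi\Phi_xN\,dx .
\]
The quadratic terms cancel in $\frac12N_1w-N_2$, so Lemma \ref{cub} bounds the first
integral by $C_A\ve D^2$. Since $|\chi|\le|z|$, the second is $O(\om(\om+D))$ by
\eqref{N}. Similarly $|\ip{\cR}{Zw}|=|\ip{Z\cR}{w}|\les\rho\om$. The last term of
\eqref{vid} is at most $JD\le\rho D$ in modulus. Thus, for $\ve$ small depending on $A$,
\[
\pa_u\ip{w_v}{Zw}+\pa_v\ip{w_u}{Zw}\le-D^2+C(\om^2+\rho^2),
\]
with $C$ independent of $A$. Multiply by $\eta^2$ and integrate over the plane. Since
$\|Zw\|\les A\|w\|_{H^1_x}$, both currents are $O(A\ve^2)$ in $L^\infty_tL^1_y$ by
\eqref{wF}. By \eqref{eta}, the left side contributes $O(A\ve^2)$. This gives
\eqref{virial}.
\end{proof}

\section{Examples}\label{ex}

We use the Darboux transformation, as in \cite{KMMV}.

\begin{lemma}
Let {\bf U1} hold, and let $V=U'^2/U-U''$ satisfy $V\ge m^2$ and $V\not\equiv m^2$ on
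$(a_-,a_+)$. Then {\bf U2} holds.
\end{lemma}
\begin{proof}
For $\mathcal D=\pa_x-K''/K'$ we have $L=\mathcal D^*\mathcal D$ and
$\mathcal D\mathcal D^*=-\pa_x^2+V(K)$. Let $\psi$ be a bounded real solution of
$L\psi=\lambda\psi$ with $0<\lambda\le m^2$. Then $\xi=\mathcal D\psi$ is bounded, and
\[
(\xi^2)''=2\xi'^2+2(V(K)-\lambda)\xi^2\ge0 .
\]
A bounded convex function is constant, so both terms vanish. Hence $\xi=0$, and
$\lambda\psi=\mathcal D^*\xi=0$.
\end{proof}

Take $U=\frac12\phi^2(1-\phi^n)^2$ with an integer $n\ge2$, and $a_-=0$, $a_+=1$. Then
{\bf U1} holds with $m=1$, and
\[
V=1+(n+1)(n-2)\phi^n+(n+1)\phi^{2n}>1,\qquad0<\phi<1 .
\]
So Theorem \ref{thm} and Corollary \ref{cor} apply. The case $n=2$ is the $\phi^6$ model.

In general $V\to m_\pm^2$ at $a_\pm$. The lemma therefore applies whenever $V$ is
nonconstant, nondecreasing up to some point and nonincreasing after it. This is the
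repulsivity condition of \cite{KMMV}.

\end{document}
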